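\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Deg}{\mathfrak{D}}

\title{Non-kinetic homotopy coherent involutions on the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether a smooth homotopy coherent action of a finite cyclic group on the 4-sphere must come from a genuine action. The answer is no. There are continuum many homotopy coherent involutions of $S^4$ that do not, although each agrees with a genuine involution over every finite skeleton of $B\Z_2$. The same holds for $\CP^2$, $S^2\times S^2$ and the K3 surface. These actions are detected by a 2-adic extension of Miyazawa's real Seiberg--Witten degree.
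\end{abstract}

\maketitle

\section{Introduction}

A smooth action of a group $G$ on a manifold $X$ gives a smooth $X$-bundle over $BG$, its Borel construction. An arbitrary smooth $X$-bundle over $BG$, taken up to isomorphism, is called a \emph{smooth homotopy coherent $G$-action}. Following Reinhold \cite{Rei}, we call it \emph{kinetic} if it is the Borel construction of a genuine smooth action. Kang, Park and Taniguchi \cite{KPT1} brought homotopy coherent actions into the study of diffeomorphisms of 4-manifolds. Their key idea is that such an action can be assembled cell by cell from diffeomorphisms with movable support, and that families Seiberg--Witten theory over the finite skeleta of $BG$ recovers equivariant invariants of genuine actions. In this article, we apply that idea to the problem of deciding whether homotopy coherent actions are kinetic.

For spheres of dimension $n\leq 3$ and groups of prime power order, they all are. Indeed, $\Diff(S^n)\simeq O(n+1)$ by the theorems of Smale and Hatcher \cite{Sma,Hat}, and every map from the classifying space of a finite $p$-group to $BO(n+1)$ comes from a representation \cite{DZ}. In particular, these spheres have only finitely many homotopy coherent involutions. Reinhold \cite{Rei} found non-kinetic actions of $SU(2)$ in high dimensions. In dimension four, non-kinetic cyclic actions have recently been constructed from Dehn twists by Lin and Sha \cite{LS} and by Kang, Park and Taniguchi \cite{KPT2}. The examples of \cite{LS}, for instance, live on $K3\#K3$ and its stabilization, and are non-kinetic because these manifolds have no nontrivial homologically trivial involutions. An argument of this kind is not available for $S^4$, where, as far as we know, the problem has been open. We settle it.

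Throughout, $\Z_2$ is the group of order two and $\Zh$ is the ring of 2-adic integers. The map $a\mapsto 9^a$ is a bijection from $\Zh$ to $1+8\Zh$.

\begin{thm}\label{thm:main}
The 4-sphere admits continuum many pairwise inequivalent non-kinetic smooth homotopy coherent $\Z_2$-actions. More precisely, there are smooth $S^4$-bundles $E_a\to\RP^\infty$, for $a\in\Zh$, with the following properties.
\begin{enumerate}
\item As a topological bundle, $E_a$ is the Borel construction of a linear involution.
\item For every $N$, the restriction of $E_a$ to $\RP^N$ is isomorphic to the restriction of the Borel construction of a smooth involution of $S^4$.
\item The $E_a$ are pairwise non-isomorphic as oriented smooth bundles.
\item If $9^a$ is not the square of an integer, then $E_a$ is non-kinetic. For example, $E_{-1}$ is non-kinetic.
\end{enumerate}
\end{thm}

By (2), no finite skeleton can witness that these actions are non-kinetic. What we use instead is an integrality property. Miyazawa \cite{Miy} associates an integer degree $d(X,\iota,\s)\geq0$ to an involution $\iota$ and a compatible spin$^c$ structure $\s$; see Section~\ref{sec:comparison}. We extend its square to an invariant $\Deg$ of homotopy coherent involutions, with values in the 2-adic numbers. The action $E_{-1}$ has $\Deg=1/9$, so it behaves like an involution of degree $1/3$.

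The method applies to any involution of nonzero degree.

\begin{thm}\label{thm:general}
Let $X$ be a closed, connected, oriented smooth 4-manifold with $b_1(X)=0$. Let $\iota$ be a smooth involution of $X$ whose fixed set has a 2-dimensional component, and let $\s$ be a spin$^c$ structure with $\iota^*\s\cong\bar\s$ and $d(X,\iota,\s)\neq0$. Then $X$ admits continuum many pairwise inequivalent non-kinetic smooth homotopy coherent $\Z_2$-actions. Each of them is topologically equivalent to $\iota$, and each agrees with a smooth involution over every finite skeleton.
\end{thm}

\begin{cor}\label{cor:examples}
The following manifolds admit continuum many non-kinetic smooth homotopy coherent $\Z_2$-actions:
\[
m\CP^2\,\#\,n\overline{\CP}{}^2\quad(m\neq n),\qquad mK3\,\#\,n(S^2\times S^2)\quad(m,n\geq0).
\]
So does every closed, simply connected smooth 4-manifold that is spin or has nonzero signature, after sufficiently many stabilizations by $S^2\times S^2$.
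\end{cor}

There is also a version for the problem of extending an action from the boundary. It applies in particular to the 4-ball with a linear involution.

\begin{cor}\label{cor:relative}
Let $W$ be a smooth integral homology 4-ball with a smooth involution whose fixed set has a 2-dimensional component. Then the involution of $\partial W$ has continuum many homotopy coherent extensions over $W$ that are inequivalent rel.\ boundary, and none of which is equivalent rel.\ boundary to a genuine extension.
\end{cor}

Our method says nothing about odd primes. Also, by (2), the mapping classes underlying our actions are realized by genuine involutions.

The main external input is a theorem of Kang, Park and Taniguchi \cite{KPT3}: the standard $S^4$ has an involution $\tau$ of degree $3$. That paper is also the closest earlier work to our gauge theoretic argument. It shows that the mapping torus of an involution of $S^4$ with a fixed 2-sphere determines the square of the degree modulo $16$, and it has applications to spaces of positive scalar curvature metrics. Comparing equivariant and families Bauer--Furuta invariants through the Borel construction goes back to Szymik \cite{Szy}. The use of the $K$-theoretic degree and of its completion is classical \cite{tD,AS}. We do not use the passage from Dehn twists to homotopy coherent actions in \cite[Proposition 3.5]{KPT1}. Remark~\ref{rem:twist} explains that it does not hold in the generality in which it is stated there.

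The proof has three steps.
\begin{itemize}
\item We localize $\tau$ in a ball. Taking the sum of a local homotopy coherent involution with itself makes it linear over one more skeleton. Hence the sum of $2^k$ copies of $\tau$ can be made linear over $\RP^{k-1}$, and the sum of $a$ copies makes sense for every $a\in\Zh$. This is done in Sections~\ref{sec:model} and \ref{sec:sums}.
\item A real structure lets the families monopole map over $S^N$ descend to $\RP^N$. Its $K$-theoretic degrees, for all $N$, combine to give $\Deg$. For a kinetic action, $\Deg$ is the square of an integer. This is done in Section~\ref{sec:BF}.
\item Adding $a$ copies of $\tau$ multiplies $\Deg$ by $9^a$. The results follow in Section~\ref{sec:proof}.
\end{itemize}

\section{Homotopy coherent involutions}\label{sec:model}

We use an explicit model for bundles over $B\Z_2=\RP^\infty$. The sphere $S^\infty=\bigcup S^N$ has the CW topology, and $S^{-1}=\emptyset$.

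\begin{defn}
A \emph{coherent involution} of $X$ is a continuous map $\varphi\colon S^\infty\to\Diff(X)$ with $\varphi(-b)=\varphi(b)^{-1}$. Two coherent involutions are \emph{equivalent} if there is a continuous map $h\colon S^\infty\to\Diff(X)$ with
\[
\varphi'(b)=h(-b)\,\varphi(b)\,h(b)^{-1}.
\]
\end{defn}

A coherent involution defines a free involution
\[
T\colon S^\infty\times X\to S^\infty\times X;\qquad (b,x)\mapsto(-b,\varphi(b)x),
\]
and hence a smooth $X$-bundle $E_\varphi=(S^\infty\times X)/T$ over $\RP^\infty$.

\begin{lem}
The assignment $\varphi\mapsto E_\varphi$ identifies equivalence classes of coherent involutions with smooth homotopy coherent $\Z_2$-actions. The kinetic actions correspond to the classes of constant maps.
\end{lem}

\begin{proof}
Any bundle over $\RP^\infty$ becomes trivial over the contractible space $S^\infty$. In a trivialization, the deck transformation has the form $T$ for some $\varphi$. Changing the trivialization by $h$ replaces $\varphi$ with $\varphi'$. If $\varphi$ is constant, then $E_\varphi$ is a Borel construction by definition.
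\end{proof}

\section{Infinite sums of involutions}\label{sec:sums}

Let $\rho=\mathrm{diag}(1,1,-1,-1)$, and let $\D$ be the group of diffeomorphisms of $\R^4$ supported in $D^4$, with the $C^\infty$ topology. Write $\bar g=\rho g\rho$.

A \emph{local cocycle} is a continuous map $\psi\colon S^\infty\to\D$ with
\[
\psi(-b)=\overline{\psi(b)}^{\,-1}.
\]
This says exactly that $\psi\rho$ is a coherent involution of $\R^4$. We write $\psi\sim\psi'$ if there is a continuous map $h\colon S^\infty\to\D$ with
\[
\psi'(b)=h(-b)\,\psi(b)\,\overline{h(b)}^{\,-1}.
\]

Let $B\subset D^4$ be a round ball centered on the fixed plane of $\rho$. The affine map $x\mapsto c+rx$ from $D^4$ onto $B$ commutes with $\rho$. Conjugation by it gives a homomorphism $j_B\colon\D\to\D$ that commutes with the bar. Fix two disjoint such balls $B'$ and $B''$, and set
\[
\psi\#\psi'=j_{B'}(\psi)\,j_{B''}(\psi').
\]
The two factors commute, so $\psi\#\psi'$ is a local cocycle, and the operation $\#$ respects $\sim$.

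Each $j_B$ is homotopic to the identity through homomorphisms, by expanding $B$ to $D^4$. The same is true of the bar, because $\rho\in SO(4)$. It follows that $\pi_0(\D)$ is abelian, and that $j_B$ and the bar act trivially on every $\pi_n(\D)$.

\begin{lem}\label{lem:double}
Let $n\geq0$, and let $\psi$ be a local cocycle with $\psi=1$ on $S^{n-1}$. Then $\psi\#\psi\sim\psi'$ for a local cocycle $\psi'$ with $\psi'=1$ on $S^n$.
\end{lem}

\begin{proof}
Let $D_\pm\subset S^n$ be the two hemispheres, oriented as subsets of $S^n$. A map $S^n\to\D$ that equals $1$ on $S^{n-1}$ has a class in $\pi_n(\D)$ on each hemisphere. It is null-homotopic if and only if the sum of these two classes vanishes. For $n=0$, the point $D_-$ is negatively oriented, so this sum is the difference of two components. Let $\epsilon=(-1)^{n+1}$ be the degree of the antipodal map.

Let $o\in\pi_n(\D)$ be the class of $\psi$ on $D_+$. By the cocycle condition, its class on $D_-$ is $-\epsilon o$. Since $\psi$ extends over $S^{n+1}$, we have $(1-\epsilon)o=0$. Thus $2o=0$ if $n$ is even.

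Put $\theta=\psi\#\psi$, which has class $2o$ on $D_+$. Choose a map $k\colon(D_+,S^{n-1})\to(\D,1)$ with class $-o$, and define $h\colon S^n\to\D$ by
\[
h(-b)=k(b),\qquad h(b)=\overline{k(b)\theta(b)}\qquad(b\in D_+).
\]
The classes of $h$ on $D_+$ and $D_-$ are $o$ and $-\epsilon o$. Their sum vanishes, so $h$ is null-homotopic and extends over $S^\infty$.

Now set $\psi'(b)=h(-b)\theta(b)\overline{h(b)}^{\,-1}$. Then $\psi'=1$ on $D_+$ by the choice of $h$, and on $D_-$ by the cocycle condition.
\end{proof}

Let $\tau$ be a smooth involution of $S^4=\R^4\cup\{\infty\}$ with a fixed 2-sphere. It is linear in a chart about a fixed point. By the disk theorem, after conjugating by an orientation-preserving diffeomorphism, we may assume that $\tau=\rho$ outside $D^4$. Then $\tau\rho\in\D$ is a constant local cocycle.

Let $\iota$ be a smooth involution of a connected oriented 4-manifold $X$, with a fixed surface. Fix an oriented chart $D^4\subset X$ in which $\iota=\rho$. Every local cocycle $\psi$ then gives a coherent involution $\psi\iota$ of $X$. When $\psi$ is the product of $m$ copies of $\tau\rho$ in disjoint balls, $\psi\iota$ is a genuine involution. It is an equivariant connected sum of $(X,\iota)$ with $m$ copies of $(S^4,\tau)$, and we denote any such sum by $\iota\#m\tau$.

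For $a=\sum_{k\geq0}e_k2^k\in\Zh$ with $e_k\in\{0,1\}$, write $a_N=\sum_{k\leq N}e_k2^k$.

\begin{prop}\label{prop:sum}
For each $a\in\Zh$, there is a coherent involution $\varphi_a$ of $X$, equal to $\iota$ outside $D^4$, with the following properties.
\begin{enumerate}
\item Over $S^N$, it is equivalent to $\iota\#a_N\tau$, by an equivalence supported in $D^4$.
\item It is equivalent to $\iota$ through homeomorphisms supported in $D^4$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\psi_0=\tau\rho$. By Lemma~\ref{lem:double}, we can inductively choose $\psi_{k+1}\sim\psi_k\#\psi_k$ with $\psi_{k+1}=1$ on $S^k$. Thus $\psi_k=1$ on $S^{k-1}$, and $\psi_k$ is equivalent to the constant cocycle consisting of $2^k$ copies of $\tau\rho$.

Choose disjoint round balls $B_0,B_1,\ldots\subset D^4$ centered on the fixed plane, and put
\[
\psi(b)=\prod_{k\,:\,e_k=1}j_{B_k}(\psi_k(b)),\qquad\varphi_a=\psi\iota.
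\]
On $S^N$, every factor with $k>N$ equals $1$. Hence $\psi$ takes values in $\D$ and is continuous on each $S^N$, so it is a local cocycle. Applying the equivalences above in $B_0,\ldots,B_N$ proves (1).

For (2), let $\mathcal H$ be the group of homeomorphisms of $\R^4$ supported in $D^4$. It is contractible by the Alexander trick. We need a map $h\colon S^\infty\to\mathcal H$ with
\[
h(-b)=\overline{h(b)}\,\psi(b)^{-1}.
\]
By the cocycle condition, this identity holds at $b$ if and only if it holds at $-b$. Given $h$ on $S^{n-1}$, extend it arbitrarily over the upper hemisphere of $S^n$, and use the identity to define it on the lower hemisphere.
\end{proof}

\begin{rem}\label{rem:twist}
Lemma~\ref{lem:double} deals with the obstruction in each dimension separately, and obstructions beyond the first cannot in general be ignored. Proposition 3.5 of the arXiv version of \cite{KPT1} asserts that, if a boundary Dehn twist is isotopic to the identity rel.\ boundary, then the corresponding $\Z_p$-action on the boundary extends to a homotopy coherent action with trivial monodromy. The commutation relation used there deals with the cells of dimension at most three. The statement can fail on the 4-cells, as follows.

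Take $X=T^4\smallsetminus\mathring B^4$, with the Hopf action on $\partial X$, and let $p$ be odd. The loop is null-homotopic in $SO(4)$, so the twist is trivial. An extension would give, after capping off linearly, a $T^4$-bundle $\pi\colon E\to B\Z_p$ with trivial monodromy and a section $s$ with normal bundle $L\oplus L$. Here $L$ is the tautological line bundle. An oriented basis of $H^1(T^4)$ extends to classes $x_1,\ldots,x_4\in H^1(E;\mathbb F_p)$ with $s^*x_i=0$, and their products form a basis of $H^*(E;\mathbb F_p)$ over $H^*(B\Z_p;\mathbb F_p)$. The class $u$ dual to the section is characterized by $\pi_!(uy)=s^*y$ for all $y$. Hence $u=x_1x_2x_3x_4$, and $s^*u=0$. But $s^*u$ is the Euler class $c_1(L)^2\neq0$.

The essential loop with weights $(1,2)$, whose square is null-homotopic, contradicts \cite[Remark 3.6]{KPT1} in the same way. This does not affect the gauge theoretic part of \cite{KPT1}.
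\end{rem}

\section{Bauer--Furuta invariant for homotopy coherent involutions}\label{sec:BF}

In this section, $X$ is a closed, connected, oriented smooth 4-manifold with $b_1(X)=0$, and $\s$ is a spin$^c$ structure on $X$. The complex index of its Dirac operator is
\[
k=\frac{c_1(\s)^2-\sigma(X)}{8}.
\]
All involutions preserve the orientation.

\subsection{Real structures}

Let $\varphi$ be a coherent involution, and let $N\geq3$. Choose a $T$-invariant fiberwise metric on $S^N\times X$. Since $H^2(S^N\times X)=H^2(X)$, there is a unique fiberwise spin$^c$ structure, up to isomorphism, that restricts to $\s$ on a fiber. Let $S^\pm$ be its spinor bundles.

An \emph{antilinear lift} is an antilinear isometry $I$ of $S^\pm$ that covers $T$ and intertwines Clifford multiplication via $dT$. It is a \emph{real structure} if $I^2=1$. We use the same terms for a genuine involution on $X$ itself, as in \cite{Kat,Miy}. The invariant metrics form a convex set, and the standard identification of spinor bundles transports lifts from one to another. So the choice of metric is immaterial.

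\begin{lem}\label{lem:unique}
Let $I$ and $I'$ be antilinear lifts over $S^N\times X$, with $I^2,I'^2\in\{\pm1\}$. Then $I$ and $I'$ are conjugate by a gauge transformation. In particular, $I^2=I'^2$.
\end{lem}

\begin{proof}
We have $I'=vI$ for a map $v\colon S^N\times X\to S^1$. Since $H^1(S^N\times X;\Z)=0$, we can write $v=e^{i\theta}$. Then $I'^2=e^{i(\theta-T^*\theta)}I^2$. Hence $\theta-T^*\theta$ takes values in $\pi\Z$ and is constant. It changes sign under $T$, so it is zero. Therefore $I'=e^{i\theta/2}Ie^{-i\theta/2}$.
\end{proof}

\begin{lem}\label{lem:exist}
Let $\iota$ be a smooth involution of $X$ with $\iota^*\s\cong\bar\s$. Then $\iota$ has an antilinear lift $J$ with $J^2=\pm1$. If $\iota$ has a fixed surface, then $J^2=1$.
\end{lem}

\begin{proof}
The isomorphism $\iota^*\s\cong\bar\s$ gives an antilinear lift $J_0$, and $J_0^2=e^{i\theta}$ for a function $\theta$ on $X$. Since $J_0$ commutes with $J_0^2$, the function $\theta+\iota^*\theta$ is a constant $2\pi m$. Put $\theta_0=\theta-\pi m$, so that $\iota^*\theta_0=-\theta_0$. Then $J=e^{-i\theta_0/2}J_0$ has square $(-1)^m$.

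At a point where $d\iota=\rho$, the map $J$ is a unit multiple of $j\circ e_3e_4$. Here $j$ is the quaternionic structure on spinors, and $e_3e_4$ acts by Clifford multiplication. Its square is $j^2(e_3e_4)^2=1$.
\end{proof}

We say that $\varphi$ is \emph{$\s$-real} if it has a real structure over $S^N$ for every $N\geq3$.

\subsection{The 2-adic degree}

We use finite-dimensional approximation in the following form; see \cite[Section 2]{BF}, \cite[Section 2]{Szy} and \cite[Section 2]{BK}.

\begin{thm}\label{thm:BF}
Let $F=l+c$ be a fiber-preserving map of real Hilbert bundles over a finite complex. Suppose that $l$ is fiberwise linear and Fredholm, that $c$ is compact, and that preimages of bounded sets under $F$ are bounded. Then $F$ determines a fiberwise pointed map of sphere bundles
\[
f\colon S^V\to S^W,\qquad [V]-[W]=\operatorname{ind}l,
\]
up to fiberwise homotopy, suspension, and linear isomorphisms of $V$ and $W$. It is natural under pullback, and it is invariant under homotopies of $F$ through such maps. If a finite group acts on $F$, then $f$ can be taken to be equivariant, and its fixed part approximates the fixed part of $F$. The monopole map of a family of closed spin$^c$ 4-manifolds with $b_1=0$ satisfies these hypotheses.
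\end{thm}

Let $I$ be a real structure over $S^N$. Choose a fiberwise spin$^c$ connection $A_0$ preserved by $I$. Such connections form a nonempty affine space, by averaging. After the usual Sobolev completions, the fiberwise monopole map is
\begin{gather*}
F\colon\ker\bigl(d^*|_{i\Omega^1}\bigr)\oplus\Gamma(S^+)\to i\Omega^+\oplus\Gamma(S^-),\\
F(\alpha,\phi)=\bigl(F^+_{A_0^t}+2d^+\alpha-q(\phi),\ D_{A_0+\alpha}\phi\bigr),
\end{gather*}
where $q(\phi)$ is the self-dual form corresponding to $(\phi\phi^*)_0$.

The map $F$ is equivariant for the involution that acts by $I$ on spinors and by $-T^*$ on forms. This is the symmetry underlying real Seiberg--Witten theory \cite{Kat,Miy}, applied to each pair of antipodal fibers. Hence $F$ descends to a map of real Hilbert bundles over $\RP^N$. Theorem~\ref{thm:BF} gives a map $f\colon S^V\to S^W$ over $\RP^N$.

The fiberwise smash square of $f$ is a map between the sphere bundles of $V_\C=V\otimes\C$ and $W_\C=W\otimes\C$. These bundles have Thom classes $u_{V_\C}$ and $u_{W_\C}$ in complex $K$-theory. Define $\kappa_N\in K(\RP^N)$ by
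\[
(f\wedge f)^*u_{W_\C}=\kappa_N\,u_{V_\C}.
\]
Thom classes are multiplicative and are preserved by complex linear isomorphisms, so $\kappa_N$ does not depend on the approximation. It does not depend on the metric or on $A_0$, by homotopy invariance, nor on $I$, by Lemma~\ref{lem:unique}. It therefore depends only on $\s$ and on the restriction of $E_\varphi$ to $\RP^N$. By naturality, $\kappa_{N+1}$ restricts to $\kappa_N$.

Let $L$ be the complexified tautological line bundle. Recall that
\[
K(\RP^{2n-1})=\Z[L]/\bigl(L^2-1,\ (1-L)^n\bigr).
\]
Setting $L=-1$ defines a ring homomorphism $K(\RP^{2n-1})\to\Z/2^n$. Let $\chi_n\in\Z/2^n$ be the image of $\kappa_{2n-1}$. These residues are compatible, so they define an element $\chi\in\Zh$.

\begin{defn}
For an $\s$-real coherent involution $\varphi$, we set
\[
\Deg(\varphi,\s)=2^{\,2k-b^+(X)}\chi\in\Zh[\tfrac12].
\]
\end{defn}

By construction, $\Deg$ is unchanged by an equivalence of coherent involutions, provided that the orientation and $\s$ are transported along it.

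\subsection{Comparison with Miyazawa's degree}\label{sec:comparison}

Let $\iota$ be a genuine involution with a real structure $J$. The monopole map of $X$ has a $\Z_2$-equivariant approximation $f\colon S^V\to S^W$. Write $V=V_+\oplus V_-$ and $W=W_+\oplus W_-$ for the eigenspace decompositions. The fixed part $f_+\colon S^{V_+}\to S^{W_+}$ is the real Bauer--Furuta map.

Let $b^+_{\mathrm{inv}}$ and $b^+_{\mathrm{anti}}$ be the dimensions of the invariant and anti-invariant parts of $H^+(X)$ under $\iota^*$. Multiplication by $i$ interchanges the two eigenspaces of spinors, and forms are acted on by $-\iota^*$. Hence
\begin{equation}\label{eq:dims}
\dim V_+-\dim W_+=k-b^+_{\mathrm{anti}},\qquad\dim V_--\dim W_-=k-b^+_{\mathrm{inv}}.
\end{equation}
If $k=b^+_{\mathrm{anti}}$, then Miyazawa's degree is $d(X,\iota,\s)=|\deg f_+|$. Otherwise, we set $d(X,\iota,\s)=0$.

\begin{prop}\label{prop:compare}
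Let $\iota$ be a genuine involution with a real structure. Then $2^{\,b^+(X)-2k}d(X,\iota,\s)^2$ is an integer, and it reduces to $\chi_n$ modulo $2^n$ for all $n\geq2$. In particular, $\Deg(\iota,\s)=d(X,\iota,\s)^2$.
\end{prop}

\begin{proof}
The map over $\RP^N$ is the Borel construction of $f$. So $\kappa_N$ is the image of the equivariant degree $\beta\in R(\Z_2)=\Z[L]/(L^2-1)$, which is defined by $(f\wedge f)^*u_{W_\C}=\beta\,u_{V_\C}$.

Restrict this identity to the fixed spheres. The Thom class of $V_\C$ restricts to $(1-L)^{\dim V_-}$ times the Thom class of $V_+\otimes\C$, and similarly for $W$. The map $f_+\wedge f_+$ pulls back the Thom class of $W_+\otimes\C$ to $d^2$ times that of $V_+\otimes\C$, where $d=d(X,\iota,\s)$. This is also true when $\dim V_+\neq\dim W_+$, since a map between even-dimensional spheres of different dimensions is zero in reduced $K$-theory. Thus
\[
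\beta\,(1-L)^{\dim V_-}=d^2\,(1-L)^{\dim W_-}.
\]
Setting $L=-1$ gives $\beta(-1)=2^{\dim W_--\dim V_-}d^2$. If $d\neq0$, then $k=b^+_{\mathrm{anti}}$, and \eqref{eq:dims} shows that the exponent is $b^+(X)-2k$.
\end{proof}

The following is our obstruction.

\begin{cor}\label{cor:integral}
If an $\s$-real coherent involution $\varphi$ is kinetic, then $\Deg(\varphi,\s)$ is the square of an integer.
\end{cor}

\begin{proof}
After transporting the orientation and $\s$ along an equivalence, we may assume that $\varphi$ is a constant map $\iota$. Restricting a real structure over $S^N$ to a pair of antipodal fibers shows that $\iota^*\s\cong\bar\s$. Lemma~\ref{lem:exist} then gives a lift $J$ on $X$ with $J^2=\pm1$. Its pullback to $S^N\times X$ is an antilinear lift with the same square. Since there is also a real structure over $S^N$, Lemma~\ref{lem:unique} gives $J^2=1$. Now apply Proposition~\ref{prop:compare}.
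\end{proof}

\section{Proof of main result}\label{sec:proof}

We need two known facts about the degree.

\begin{thm}[{\cite[Section 2.3]{Miy}}]\label{thm:product}
Let $(X_i,\iota_i,\s_i)$, for $i=1,2$, be closed connected 4-manifolds with $b_1=0$, involutions and real structures, and suppose that $k=b^+_{\mathrm{anti}}$ for both. For an equivariant connected sum at points of fixed surfaces, we have
\[
d(X_1\#X_2,\iota_1\#\iota_2,\s_1\#\s_2)=d(X_1,\iota_1,\s_1)\,d(X_2,\iota_2,\s_2).
\]
\end{thm}

\begin{thm}[{\cite[Section 1]{KPT3}}]\label{thm:three}
There is a 2-knot in $S^4$ whose branched double cover is diffeomorphic to the standard $S^4$, and whose deck involution $\tau$ has degree $3$.
\end{thm}

From now on, $\varphi_a$ denotes the coherent involution of Proposition~\ref{prop:sum} for this $\tau$.

\begin{prop}\label{prop:value}
Let $(X,\iota,\s)$ be as in Theorem~\ref{thm:general}, and let $d=d(X,\iota,\s)$. Then $\varphi_a$ is $\s$-real, and
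\[
\Deg(\varphi_a,\s)=9^a\,d^2.
\]
\end{prop}

\begin{proof}
Let $N=2n-1\geq3$. Over $S^N$, the coherent involution $\varphi_a$ is equivalent to $\iota\#a_N\tau$, by an equivalence supported in a ball. Diffeomorphisms supported in a ball preserve $\s$. The involution $\iota\#a_N\tau$ has a real structure by Lemma~\ref{lem:exist}, so $\varphi_a$ is $\s$-real.

By Theorems~\ref{thm:product} and \ref{thm:three}, the degree of $\iota\#a_N\tau$ is $3^{a_N}d$. Proposition~\ref{prop:compare} now gives
\[
\chi_n(\varphi_a)\equiv 9^{a_N}\cdot2^{\,b^+(X)-2k}d^2\pmod{2^n}.
\]
As $n\to\infty$, we have $a_N\to a$, and hence $9^{a_N}\to9^a$, in $\Zh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $d\neq0$, the map $a\mapsto9^ad^2$ is injective. By Corollary~\ref{cor:integral}, $\varphi_a$ is non-kinetic for all but countably many $a$.

A fixed coherent involution has only countably many values of $\Deg$, one for each suitable choice of orientation and spin$^c$ structure. So each equivalence class contains $\varphi_a$ for at most countably many $a$. This gives continuum many non-kinetic classes. The remaining assertions are contained in Proposition~\ref{prop:sum}.
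\end{proof}

It remains to supply involutions of nonzero degree.

\begin{lem}\label{lem:degrees}
Let $\iota$ be an involution with a real structure.
\begin{enumerate}
\item If $k=b^+_{\mathrm{anti}}=0$, then $d(X,\iota,\s)$ is odd.
\item The linear involution $\rho$ of $S^4$ has degree $1$.
\item The covering involution of a K3 surface branched over a smooth plane sextic has degree $2$ for the spin structure.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $f_+$ is equivariant for the involution $\phi\mapsto-\phi$. On the fixed part $\phi=0$, the real monopole map is $\alpha\mapsto F^+_{A_0^t}+2d^+\alpha$ on anti-invariant forms. This is an affine isomorphism, because $b_1=b^+_{\mathrm{anti}}=0$. By Smith theory, the degree of $f_+$ is congruent modulo $2$ to the degree $\pm1$ of its fixed part.

(2) Use the round metric and the spin connection. By the Weitzenb\"ock formula, the origin is the only zero of the real monopole map, and the linearization there is an isomorphism.

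(3) The involution fixes a K\"ahler class and negates the holomorphic 2-form. Hence $k=b^+_{\mathrm{anti}}=2$. Use an invariant Ricci-flat K\"ahler metric and the spin connection. By the Weitzenb\"ock formula, the origin is again the only zero, so the degree is the local degree there.

The kernel of the real linearization is the real plane $P$ of $J$-fixed parallel spinors. The cokernel is the plane of anti-invariant parallel self-dual forms. The leading term of the Kuranishi map is $-q|_P$. An orthonormal basis $\phi_1,\phi_2$ of $P$ is a unitary basis of the parallel spinors. In this basis, the spinor $\phi=\phi_1\cos t+\phi_2\sin t$ satisfies
\[
(\phi\phi^*)_0=\frac12\begin{pmatrix}\cos2t&\sin2t\\ \sin2t&-\cos2t\end{pmatrix}.
\]
So the leading term vanishes only at the origin and has degree $\pm2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $(X,\iota)=(S^4,\rho)$, and let $E_a=E_{\varphi_a}$. Proposition~\ref{prop:sum} gives (1) and (2). By Lemma~\ref{lem:degrees} and Proposition~\ref{prop:value}, we have $\Deg(\varphi_a,\s)=9^a$. Since $S^4$ has a unique spin$^c$ structure, this gives (3). Corollary~\ref{cor:integral} gives (4). The first assertion is a case of Theorem~\ref{thm:general}.
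\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
On $\overline{\CP}{}^2$, take complex conjugation and a spin$^c$ structure with $c_1^2=-1$. On $S^2\times S^2$, take rotation by $\pi$ in one factor and the spin structure. Both involutions have fixed surfaces, and both have odd degree by Lemma~\ref{lem:degrees}(1). On $K3$, take the involution of Lemma~\ref{lem:degrees}(3).

By Theorem~\ref{thm:product}, every equivariant connected sum of these has nonzero degree. For $n>m$, we have
\[
m\CP^2\,\#\,n\overline{\CP}{}^2\cong m(S^2\times S^2)\,\#\,(n-m)\overline{\CP}{}^2,
\]
and for $n<m$ we reverse the orientation. So Theorem~\ref{thm:general} applies to all the listed manifolds.

Finally, suppose that $X$ is closed and simply connected, and that it is spin or has nonzero signature. By Rokhlin's theorem and the classification of indefinite forms, some stabilization of $X$ has the intersection form of a listed manifold, up to orientation. By Wall's theorem \cite{Wal}, the two become diffeomorphic after further stabilizations.
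\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:relative}]
Apply Proposition~\ref{prop:sum} in the interior of $W$. The double $X=W\cup-W$ is a homology 4-sphere, and the doubled involution has odd degree $d$ by Lemma~\ref{lem:degrees}(1).

Glue the unchanged involution of $-W$ to the coherent involution $\varphi_a$ of $W$. This gives the coherent involution $\varphi_a$ of $X$, which has $\Deg=9^ad^2$. An equivalence rel.\ boundary extends over $-W$ by the identity, and a genuine extension over $W$ gives a genuine involution of $X$. So the extensions $\varphi_a$ are pairwise inequivalent rel.\ boundary. By Corollary~\ref{cor:integral}, only countably many of them are equivalent to genuine extensions.
\end{proof}

\end{document}
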